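\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Problem}{Problem}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Exponents, slices, and the gap conjecture]
{Complex singularity exponents, slices, and Koll\'ar's optimal gap conjecture in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a complex singularity exponent in four variables which is smaller than $1$ is at most $1805/1806$. This bound is attained. It is the value conjectured by Koll\'ar, whose conjecture was previously known in at most three variables. The proof uses two-dimensional slices: either a generic plane section bounds the Milnor number, or the slices at the scale of an extremal valuation carry a fibration by curves of genus one. As applications, we obtain the optimal gap on fourfolds with quotient singularities and the optimal gap below $1/2$ in three variables.
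\end{abstract}

\maketitle

\section{Backgrounds and Motivations}

The complex singularity exponent, or log canonical threshold, measures a singularity by the negative powers of its equation that are locally integrable. The value $1$ is special, because it is taken exactly by the log canonical hypersurfaces. In each dimension the exponents smaller than $1$ stay a definite distance away from $1$, and Koll\'ar has conjectured the exact size of this gap.

We determine the gap in dimension four, which was the first open case. Our starting point is the slicing method of Guan and Zhou \cite{GZ}.

\subsection{Organization of the paper}

The rest of this section recalls the slicing method and states the problem (Problem \ref{prob}). Section \ref{s:main} contains its solution in dimension four (Theorem \ref{t:main}, main theorem) and the applications. Section \ref{s:prep} collects the tools. The main theorem is proved in Section \ref{s:proof}, and the applications in Section \ref{s:appl}.

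\subsection{Exponents and generic slices}

Let $I=(f_1,\dots,f_r)$ be an ideal of holomorphic germs at the origin $o\in\C^n$. Its complex singularity exponent is
$$c_o(I)=\sup\Big\{t\geq 0:\ \Big(\sum|f_j|^2\Big)^{-t}\text{ is integrable near }o\Big\}.$$
Inserting a factor $|g|^2$ in the integrand defines the jumping number attached to $g$.

Guan and Zhou \cite{GZ} studied the exponents $c_k$ of the restrictions to generic $k$-planes, and proved that $c_k-c_{k-1}\geq c_{k+1}-c_k$. In their proof a neighbourhood of $o$ is swept out by slices. The Jacobian of the sweeping map then shows that the exponent of the ambient germ is at most a \emph{jumping number} of a generic slice. So a large exponent forces the slices to be mildly singular. This is the idea we use.

\subsection{The problem of the optimal gap}

Sylvester's sequence $2,3,7,43,1807,\dots$ is defined by $a_1=2$ and $a_{k+1}=a_1\cdots a_k+1$. One has
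$$c_o(z_1^{a_1}+\dots+z_n^{a_n})=\frac1{a_1}+\dots+\frac1{a_n}=1-\frac1{a_{n+1}-1}.$$
The following question is conjectured to have a positive answer in \cite[(8.1)]{Kol08}; see also \cite[8.16]{Kol97}.

\begin{Problem}\label{prob}
Let $f$ be holomorphic near $o\in\C^n$, with $c_o(f)<1$. Does it follow that $c_o(f)\leq 1-1/(a_{n+1}-1)$?
\end{Problem}

For $n=1,2$ the answer follows from the lists of all exponents. For $n=3$ the bound $41/42$ is due to Koll\'ar \cite[5.5.7]{Kol94}. Soundararajan \cite{Sou} treated sums of powers $\sum z_i^{b_i}$ in every dimension. That some gap exists in every dimension follows from the ascending chain condition of de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM}, extended to singular spaces in \cite{HMX}. These proofs do not give its size. Optimal gaps for related thresholds on surfaces were found by Liu and Shokurov \cite{LS} and by He and Shokurov \cite{HS}. To our knowledge, Problem \ref{prob} was open for every $n\geq4$.

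One difficulty is that the Newton polyhedron need not detect that $c_o(f)<1$.

\textbf{Example.} Let $Q=z_1z_4-z_3^2$ and $f=Q^2+z_2^3+z_1^3z_3+z_4^{19}$. Because of the monomials $z_1^2z_4^2$, $z_3^4$ and $z_2^3$, a valuation that is monomial in $z$ gives no upper bound for $c_o(f)$ below $13/12$. But the valuation that is monomial in $(Q,z_2,z_3,z_4)$, with weights $(\frac12,\frac13,\frac{22}{133},\frac1{19})$, gives $c_o(f)\leq 797/798$.

\section{Main results and applications}\label{s:main}

\subsection{Main theorem: the solution of Problem \ref{prob} in dimension four}

\begin{Theorem}[main theorem]\label{t:main}
Let $I$ be an ideal of holomorphic germs at $o\in\C^4$. If $c_o(I)<1$, then
$$c_o(I)\leq\frac{1805}{1806}.$$
\end{Theorem}

Equality holds for $z_1^2+z_2^3+z_3^7+z_4^{43}$. We do not settle Problem \ref{prob} for $n\geq5$.

\subsection{Applications of the main theorem}

The first application is the form in which the conjecture is stated in \cite{Kol08}.

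\begin{Corollary}\label{c:int}
Let $f$ be holomorphic near $o\in\C^4$. If $|f|^{-2t}$ is integrable near $o$ for $t=1805/1806$, then it is integrable near $o$ for every $t<1$.
\end{Corollary}

\begin{Corollary}\label{c:quot}
No ideal on a fourfold with quotient singularities has log canonical threshold in $(1805/1806,1)$.
\end{Corollary}

\begin{Corollary}\label{c:three}
Let $g$ be holomorphic near $o\in\C^3$.

$(1)$ If $c_o(g)<1/2$, then $c_o(g)\leq\frac12-\frac1{1806}=c_o(z_1^3+z_2^7+z_3^{43})$.

$(2)$ If $c_o(g)<1$, then $c_o(g)\leq 41/42$.
\end{Corollary}

Part (2) is Koll\'ar's theorem, which is not used in our proof.

\subsection{The method}

We attach weights $x_1\geq x_2\geq x_3\geq x_4$, with sum $c_o(I)$, to a valuation computing the exponent.

If $x_1+2x_2\leq9/10$, then $x_3$ and $x_4$ are large. The slicing method of \cite{GZ} then gives a function with the same exponent and Milnor number at most $405$. This is too small for the denominator of the exponent.

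If $x_1+2x_2>9/10$, we take slices at the scale of the valuation. The level curves of the function on these slices have genus one. Their invariants, of weights $4$ and $6$, reduce the problem to an inequality on an orbifold curve.

Several other ideas are borrowed. The cone over a Koll\'ar component is used as in Li and Xu \cite{LX}. The changes of variable in Proposition \ref{p:fibre} are the first steps of MacLane's construction of key polynomials \cite{Mac}. Lemma \ref{l:quartic} is a valuative form of Kodaira's canonical bundle formula; Weierstrass models attached to Sylvester's sequence are studied by Alexeev \cite{Ale}. Lemma \ref{l:curve} uses the product--sum argument of \cite{Sou,Ave}. Bounding a denominator by a Betti number, through Euler's function, is a familiar device for the index of Calabi--Yau varieties.

\section{Some preparatory results}\label{s:prep}

\subsection{Exponents and Milnor numbers}

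We write $\mu$ for the Milnor number at $o$, $\mathfrak m$ for the maximal ideal, and $\varphi$ for Euler's function. The following facts are known.

\begin{Proposition}\label{p:known}
$(1)$ $c_o(I+J)\leq c_o(I)+c_o(J)$ \cite{DK}.

$(2)$ A general linear combination $f$ of generators of $I\subseteq\mathfrak m$ has $c_o(f)=\min\{1,c_o(I)\}$ \cite[Section 9.2]{Laz}.

$(3)$ In an algebraic family of polynomials vanishing at $o$, the exponent is lower semicontinuous and $\mu$ is upper semicontinuous in the Zariski topology \cite{DK,AGV}.

$(4)$ For $f,g$ vanishing at the origin and depending on disjoint sets of variables, $c_o(f+g)=\min\{1,c_o(f)+c_o(g)\}$ and $\mu(f+g)=\mu(f)\mu(g)$ \cite{Kol97,AGV}.

$(5)$ If $F$ has an isolated critical point at $o$, and $c_o(F)<1$ has denominator $d$, then $\varphi(d)\leq\mu(F)$.
\end{Proposition}

For (5), $-c_o(F)$ is a root of the Bernstein--Sato polynomial \cite[10.6]{Kol97}. By \cite{Mal}, a primitive $d$-th root of unity is then an eigenvalue of the monodromy. The characteristic polynomial of the monodromy has degree $\mu(F)$ and integer coefficients.

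\subsection{A jumping number on generic planes}

The next lemma applies the idea of \cite[Section 6.4]{GZ} in codimension two.

\begin{Lemma}\label{l:plane}
Let $f$ be holomorphic near $o\in\C^4$, with $f(o)=0$ and $c_o(f)>14/15$. Then there is a linear plane $V$ with $\mu(f|_V)\leq9$.
\end{Lemma}

\begin{proof}
Let $B$ be a small ball. By polar coordinates and unitary invariance,
$$\int_B|f|^{-28/15}=\mathrm{const}\cdot\int_{V\in G(2,4)}\int_{B\cap V}|z|^4|f|^{-28/15}.$$
Fix $V$ for which the inner integral is finite, and put $g=f|_V$.

Take any local coordinates $(y_1,y_2)$ on $V$ and weights $a\geq b>0$. Let $d$ be the least weighted degree of a monomial of $g$. Where $|y_1|\asymp r^a$ and $|y_2|\asymp r^b$, we have $|z|\gtrsim r^b$ and $|g|\lesssim r^d$. So finiteness of the integral forces
\begin{equation}\label{e:plane}
a+3b>\tfrac{14}{15}\,d .
\end{equation}
The weights $(1,1)$ give $\ord g\leq4$. If $\ord g=1$, then $\mu(g)=0$. For the other cases we use the normal forms in \cite{AGV}.

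Let $\ord g=4$. If the quartic part is divisible by $y_1^2$, the weights $(3,2)$ give $d\geq10$, against \eqref{e:plane}. So the quartic part has four distinct factors, and $\mu(g)=9$.

Let $\ord g=3$, with cubic part $y_1^3$. If neither $y_2^4$ nor $y_1y_2^3$ occurs, the weights $(5,3)$ give $d=15$, against \eqref{e:plane}. So $g$ has type $E_6$ or $E_7$, and $\mu(g)\leq7$.

In the remaining cases $g$ has type $D_k$ or $A_k$, with $k\leq\infty$, and $\mu(g)=k$. Suppose $k\geq10$. Then $y_1^2y_2+y_2^{k-1}$ violates \eqref{e:plane} for the weights $(4,1)$, and $y_1^2+y_2^{k+1}$ violates it for the weights $(5,1)$.
\end{proof}

\subsection{Divisorial valuations and discs}

A function field is a finitely generated extension of $\C$. A \emph{divisorial valuation} is a valuation $\xi=r\ord_E$, where $r\in\Q_{>0}$ and $E$ is a prime divisor on a smooth model. For a rational form $\Omega$ of top degree we put
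$$\xi(\Omega)=r(1+\ord_E\Omega).$$
Thus $\xi(dz)$, for $dz=dz_1\wedge\dots\wedge dz_n$, is the log discrepancy. The \emph{initial form} of a function is its class in the graded ring of $\xi$. We extend valuations to algebraic extensions without comment, and use four standard facts.

(V1) Finite extensions do not change $\xi(\Omega)$, nor the property of being divisorial. The restriction of $\xi$ to a subfield is divisorial or trivial.

(V2) One has $\xi(d\phi_1\wedge\dots\wedge d\phi_n)\geq\sum\xi(\phi_i)$. Equality holds exactly when the initial forms of the $\phi_i$ are algebraically independent.

(V3) Let $\xi$ be a divisorial valuation of $F(y)$ that is nontrivial on $F$. Then there are a \emph{centre} $a\in\overline F$ and a \emph{radius} $\rho\in\Q$ such that
$$\xi(y-b)=\min\{\rho,\xi(a-b)\}\quad(b\in\overline F),\qquad \xi(dy\wedge\Omega)=\rho+\xi(\Omega)$$
for top forms $\Omega$ of $F$. Conversely, a divisorial valuation of $F$, a centre and a rational radius define a divisorial valuation of $F(y)$.

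(V4) If $\xi$ is centred at $o\in\C^n$, then $\xi(dz)\geq c_o(f)\,\xi(f)$.

To find the centre in (V3), take a function whose residue is transcendental over the residue field of $F$, and split it into linear factors over $\overline F$. One of these factors, suitably scaled, has transcendental residue.

\subsection{Binary quartics}

For $q=\sum_{i=0}^4q_iy^i$ put
\begin{align*}
G_4(q)&=12q_4q_0-3q_3q_1+q_2^2,\\
G_6(q)&=72q_4q_2q_0+9q_3q_2q_1-27q_4q_1^2-27q_3^2q_0-2q_2^3 .
\end{align*}
We recall three classical properties (see \cite{Wei,Fis}). First, $G_k$ is homogeneous of degree $k/2$, and $G_k(q(a+by))=b^kG_k(q)$. Second, for $q\neq0$, both invariants vanish exactly when $q$ has a root of multiplicity at least $3$ on $\mathbb P^1$. Third, let $q$ have degree $3$ or $4$ and no multiple root. Then, up to numerical factors, $G_4$ and $G_6$ are the Weierstrass invariants of the genus one curve $Y^2=q(y)$ with the differential $dy/Y$. In particular they depend only on the curve and the differential, and multiplying the differential by $\tau$ multiplies $G_k$ by $\tau^{-k}$.

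\begin{Lemma}\label{l:quartic}
Let $F$ be a function field with a top form $\Omega$ and a divisorial valuation $w$, extended to $\overline F$. Let $q\in\overline F[y]$ have degree $3$ or $4$ and no multiple root. Then
$$\min_\zeta\ \zeta\Big(\frac{dY\wedge dy\wedge\Omega}{Y^2-q(y)}\Big)=w(\Omega)-\min_{k=4,6}\frac{w(G_k(q))}{k},$$
where $\zeta$ runs over the divisorial valuations of $\overline F(Y,y)$ extending $w$.
\end{Lemma}

\begin{proof}
Let $\rho_2$ be the radius of $y$ over $F$, and $\rho_1$ the radius of $Y$ over $F(y)$. The quantity to be minimized is
$$w(\Omega)+\rho_2+\rho_1-\zeta(Y^2-q).$$
Both values $\zeta(Y\pm\sqrt q)$ are at most $\rho_1$, and the smaller one is at most $\zeta(q)/2$. Hence $\rho_1-\zeta(Y^2-q)\geq-\zeta(q)/2$. Equality holds when $Y$ has centre $0$ and radius $\zeta(q)/2$.

Let $a$ be the centre of $y$, and choose $b\in\overline F$ with $w(b)=\rho_2$. Write $q(a+by)=h\,q^*(y)$, where $q^*$ has integral coefficients and nonzero reduction. Then $\zeta(q)=w(h)$ and $b^kG_k(q)=h^{k/2}G_k(q^*)$. Therefore
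$$\rho_2-\zeta(q)/2\geq-w(G_k(q))/k\qquad(k=4,6).$$
Equality holds for some $k$ if the reduction of $q^*$ has no root of multiplicity at least $3$ on $\mathbb P^1$.

To achieve this, take three roots $e_1,e_2,e_3$ of $q$, numbered so that $w(e_1-e_2)$ is the largest of the three values $w(e_i-e_j)$. Put $a=e_1$ and $b=e_2-e_1$. The corresponding roots of $q^*$ reduce to three distinct points of $\mathbb P^1$, so no triple root can occur.
\end{proof}

\subsection{The cone of an extremal valuation}

\begin{Proposition}\label{p:cone}
Let $\mathfrak a\subset\C[z_1,\dots,z_4]$ be $\mathfrak m$-primary, with $c=c_o(\mathfrak a)<1$. Let $f$ be a general linear combination of its generators. There is a divisorial valuation $v$ centred at $o$, with $v(f)=1$ and $v(dz)=c$, whose graded ring $R=\operatorname{gr}_v\C[z]$ is a finitely generated normal domain.

Let $X=\operatorname{Spec}R$ and $K=\C(X)$, and write $\bar\phi$ for the initial form of $\phi$. There is a rational $4$-form $\omega$ on $X$, homogeneous of degree $c$, with the following properties.

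$(1)$ $\omega$ has no zeros or poles on the smooth locus of $X$.

$(2)$ $\xi(\omega)\geq c\,\xi(\bar f)$ for every divisorial valuation $\xi$ of $K$, whether or not it has a centre on $X$.

$(3)$ Suppose that $dz=d\phi_1\wedge\dots\wedge d\phi_4$, where the $\phi_i$ lie in an algebraic extension of $\C(z)$ with the same value group, and the $\bar\phi_i$ are algebraically independent. Then $\omega=d\bar\phi_1\wedge\dots\wedge d\bar\phi_4$.
\end{Proposition}

\begin{proof}
We use the following known result (\cite[Lemma 1]{Xu}, \cite[Sections 2.3 and 2.4]{LX}; see also \cite{Blu}). The exponent of $\mathfrak a$ is computed by a Koll\'ar component $S$ over $o$. If $\mathfrak a_k=\{\ord_S\geq k\}$, then $\bigoplus_{k\in\Z}\mathfrak a_kt^{-k}$ is finitely generated, and $R=\bigoplus\mathfrak a_k/\mathfrak a_{k+1}$ is a normal domain.

Put $N=\ord_S(f)=\ord_S(\mathfrak a)$ and $v=\ord_S/N$. Let $A=cN$ be the log discrepancy of $S$, and let $\mathcal X=\operatorname{Spec}\bigoplus\mathfrak a_kt^{-k}$. Then $X=\{t=0\}$ is a normal Cartier divisor in $\mathcal X$, with complement $\C^4\times\C^*$. The function $t^{-\ord_S\phi}\phi$ restricts to $\bar\phi$ on $X$.

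By (V3), the form $t^{-A}dz\wedge dt$ has order zero along $X$. It has no zeros or poles elsewhere. Define $\omega$ as the residue of $t^{-A}dz\wedge dt/t$ along $X$. It is homogeneous of degree $c$, and (1) holds because $\mathcal X$ is smooth along the smooth locus of $X$. In (3) we have $\sum v(\phi_i)=c$ by (V2). So $t^{-A}dz\wedge dt/t$ is the product of the forms $d(t^{-Nv(\phi_i)}\phi_i)$ with $dt/t$, which proves (3).

For (2), choose a projective log resolution $W\to\C^4\times\C$ of $\{tf=0\}$ on which $\ord_X$ is given by a divisor $X'$. It lies over $(o,0)$, so it is projective. Consider
$$B=c\dv(f)-\dv(dz\wedge dt/t)=c\dv(t^{-N}f)-\dv(t^{-A}dz\wedge dt/t).$$
Since $c_o(f)=c$, the pair $(\C^4\times\C,\,c\dv f+\{t=0\})$ is log canonical at $(o,0)$. So the coefficients of $B$ near $X'$ are at most $1$. The coefficient of $X'$ is $1$. By adjunction, $c\dv\bar f-\dv\omega=(B-X')|_{X'}$. This is a simple normal crossing divisor, with coefficients at most $1$, on a smooth projective model of $K$. This proves (2).
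\end{proof}

\subsection{An inequality on orbifold curves}

\begin{Lemma}\label{l:curve}
Let $C$ be a smooth projective curve of genus $g$. Let $r_p$, $p\in C$, be positive integers, almost all equal to $1$. Put
$$\chi=2-2g-\sum_p(1-1/r_p),$$
and suppose that $0<\chi<\delta$. For each $k$ in a nonempty subset of $\{4,6\}$, let $n_{k,p}\geq0$ be integers with $\sum_pn_{k,p}/r_p=k\delta$. Suppose that for every $p$ there is a $k$ with $n_{k,p}\leq k$. Then $1-\chi/\delta\geq1/301$.
\end{Lemma}

\begin{proof}
Put $\vartheta=1-\chi/\delta$, and assume $\vartheta<1/301$. Since $\chi>0$, we have $g=0$, and at most three $r_p$ exceed $1$.

If there are three, they are $(2,2,r)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. Their least common multiple $\ell$ satisfies $\ell\chi\in\{1,2\}$. Since $k\ell\delta$ is an integer, $\delta-\chi\geq1/(6\ell)\geq\chi/12$. Hence $\vartheta\geq1/13$, a contradiction.

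So there are distinct points $p_1,p_2$, with $r_{p_1}\leq r_{p_2}$, outside which $r_p=1$. Put $\alpha=1/(\delta r_{p_1})$ and $\beta=1/(\delta r_{p_2})$. Then $\alpha\geq\beta$ and $\alpha+\beta=1-\vartheta<1$.

Choose $k$ with $n_{k,p_2}\leq k$, and put
$$x=\frac1k\Big(n_{k,p_1}+r_{p_1}\sum_{p\neq p_1,p_2}n_{k,p}\Big),\qquad y=\frac{n_{k,p_2}}k .$$
Then $x,y\in\frac1k\Z$, $x\alpha+y\beta=1$ and $0\leq y\leq1$. Hence $x>1$. In the same way, the hypothesis at $p_1$ gives $x',y'\in\frac1{k'}\Z$ with $x'\alpha+y'\beta=1$ and $0\leq x'\leq1<y'$.

The determinant $\Delta=xy'-x'y$ satisfies $0<\Delta\leq xy'\leq1/(\alpha\beta)$. By Cramer's rule,
$$\vartheta\Delta=\Delta-(y'-y)-(x-x'),$$
which is a positive multiple of $1/(kk')$. Therefore $\vartheta\geq\alpha\beta/36$.

Finally $x\geq7/6$, so $\beta\leq\alpha\leq6/7$. From $(\frac67-\alpha)(\frac67-\beta)\geq0$ we get
$$\alpha\beta\geq\frac67\Big(\alpha+\beta-\frac67\Big)>\frac67\Big(\frac{300}{301}-\frac67\Big)=\frac{36}{301}.$$
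Thus $\vartheta>1/301$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t:main} (main theorem)}\label{s:proof}

Suppose that $1805/1806<c_o(I)<1$. By Proposition \ref{p:known}(1), the same inequalities hold for $\mathfrak a=I+\mathfrak m^M$ when $M$ is large. This ideal is generated by polynomials. Put
$$c=c_o(\mathfrak a),\qquad \eta=1-c\in(0,\tfrac1{1806}).$$
Take $f,v,R,X,K,\omega$ from Proposition \ref{p:cone}. Then $c_o(f)=c$, and $v$ has value group $\frac1N\Z$.

\subsection{The four weights}

\begin{Lemma}\label{l:coord}
After a polynomial change of coordinates,
$$v(\mathfrak m)=v(z_4)\leq v(z_3)\leq\min\{v(z_1),v(z_2)\},$$
and $\bar z_3,\bar z_4$ are algebraically independent.
\end{Lemma}

\begin{proof}
Number the coordinates so that $v(z_4)=v(\mathfrak m)$. Suppose that $\bar z_i$ and $\bar z_4$ are algebraically dependent for some $i\leq3$. By homogeneity $\bar z_i^{\,a}=\tau\bar z_4^{\,b}$, with $\tau\in\C^*$ and $a,b$ coprime. Then $\bar z_4$ has a homogeneous $a$-th root in $K$. This root lies in $R$, because $R$ is normal. The least positive degree in $R$ is $v(z_4)$, so $a=1$.

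Replacing $z_i$ by $z_i-\tau z_4^b$ increases $v(z_i)$. Since $\sum v(z_j)\leq c$ by (V2), this process stops. Now reorder $z_1,z_2,z_3$.
\end{proof}

Put $x_3=v(z_3)$ and $x_4=v(z_4)$. We next regard $f$ as a polynomial in $z_1,z_2$ over a valued field.

Let $\widehat M$ be the completion of $\C(z)$ at $v$, and let $\pi$ satisfy $\pi^{Nx_4}=z_4$. The element $z_4$ is a unit times the $Nx_4$-th power of a uniformizer. So $\widehat M(\pi)$ is unramified over $\widehat M$, the element $\pi$ is a uniformizer, and all initial forms of elements of $\widehat M(\pi)$ lie in $K(\bar\pi)$. Write $\tilde\phi$ for the residue of $\pi^{-Nv(\phi)}\phi$.

Let $L$ be the algebraic closure of $\C(z_3,z_4)$ in $\widehat M(\pi)$. Denote its valuation ring by $L^\circ$ and its residue field by $\kappa$. By Hensel's lemma, $\kappa$ is algebraically closed in the residue field of $\widehat M(\pi)$.

For $i=1,2$, choose $u_i\in z_i+L^\circ$ with $v(u_i)$ maximal. This is possible because $dz=du_1\wedge du_2\wedge dz_3\wedge dz_4$, so that the values are bounded by (V2). By maximality, $\tilde u_i$ is transcendental over $\kappa$. Exchanging $z_1$ and $z_2$ if necessary, assume $v(u_2)\leq v(u_1)$. Define
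$$x_2=v(u_2),\qquad x_1=c-x_2-x_3-x_4 .$$
Then $f\in L^\circ[u_1,u_2]$, and
\begin{equation}\label{e:order}
x_1\geq v(u_1)\geq x_2\geq x_3\geq x_4>0 .
\end{equation}

Let $u=u_1-\gamma(u_2)$ with $\gamma\in L[u_2]$. Consider the monomial valuation
$$w\Big(\sum\phi_{ij}u^iu_2^j\Big)=\min\{v(\phi_{ij})+iv(u)+jx_2\},\qquad\phi_{ij}\in L.$$
The \emph{reduction} $\phi_w\in\kappa[Y_1,Y_2]$ is the sum of the terms $\tilde\phi_{ij}Y_1^iY_2^j$ for which the minimum is attained.

\begin{Lemma}\label{l:roots}
We have $v(u)\leq x_1$ and $w(f)\leq1-2(x_1-v(u))$. The polynomial $f_w$ has degree at least $2$ in $Y_1$. Moreover:

$(1)$ if $v(u)=x_1$, then $w=v$;

$(2)$ if $v(u)<x_1$, then $P(\tilde u,\tilde u_2)=0$ for an irreducible $P\in\kappa[Y_1,Y_2]$ involving $Y_1$, and $P^2$ divides $f_w$.
\end{Lemma}

\begin{proof}
By (V2), $v(du_2\wedge dz_3\wedge dz_4)=x_2+x_3+x_4$. So by (V3), the radius of $u$ over $L(u_2)$ is $x_1$. Let $a$ be a centre. Then $v(u)=\min\{x_1,v(a)\}$, and $w$ is the extension with centre $a$ and radius $v(u)$. This gives $v(u)\leq x_1$ and (1).

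Regard $f$ as a polynomial in $u$. Let $m$ be the number of its roots $b$ with $v(b-a)\geq x_1$, counted with multiplicity. For small rational $s>0$, let $v_s$ be the extension with centre $a$ and radius $x_1-s$. It is centred at $o$, and it has $v_s(dz)=c-s$ and $v_s(f)=1-ms$. By (V4), $cm\geq1$. Hence $m\geq2$.

Each of these $m$ roots contributes $x_1-v(u)$ to $v(f)-w(f)$, and the other roots contribute nonnegatively. This gives the bound for $w(f)$.

If $v(u)=x_1$, then $f_w$ has degree $m$ in $Y_1$. If $v(u)<x_1$, then $\tilde u=\tilde a$ is algebraic over $\kappa(\tilde u_2)$, and the $m$ roots all reduce to $\tilde a$. So $P^m$ divides $f_w$, by Gauss's lemma.
\end{proof}

Take $u=u_1$. Since $f$ has coefficients in $L^\circ$, the monomials $Y_1^iY_2^j$ of $f_w$ satisfy $iv(u_1)+jx_2\leq w(f)$. Lemma \ref{l:roots} gives $2v(u_1)\leq1-2(x_1-v(u_1))$, that is,
\begin{equation}\label{e:half}
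x_1\leq\tfrac12 .
\end{equation}

\subsection{The case $x_1+2x_2\leq9/10$}

By \eqref{e:order} and \eqref{e:half}, we have $x_1+x_2+x_3\leq9/10$ and $x_1+x_2\leq7/10$. Hence
$$x_3\geq x_4\geq\tfrac1{10}-\eta,\qquad x_3+x_4\geq\tfrac3{10}-\eta .$$
Choose a weighted homogeneous polynomial $g(Z_3,Z_4)$ from the following table.
$$
\begin{array}{c|c|c|c}
\text{range of }x_4&\text{consequence}&g&\mu(g)\\ \hline
x_4\geq1/8&x_3>1/7&Z_3^7+Z_4^8&42\\
1/10\leq x_4<1/8&x_3>1/6&Z_3^6+Z_4^{10}&45\\
x_4<1/10&5x_3+x_4>1,\ \ 11x_4>1&Z_3^5Z_4+Z_4^{11}&45
\end{array}
$$
Let $V$ be a plane given by Lemma \ref{l:plane}. Write $V=\{\ell_3=\ell_4=0\}$, where $\ell_3,\ell_4$ are linear forms and $\ell_3$ is a combination of $z_1,z_2,z_3$. Then $v(\ell_3)\geq x_3$ and $v(\ell_4)\geq x_4$. So $v(g(\ell_3,\ell_4))\geq1$.

Put $F_s=f+s\,g(\ell_3,\ell_4)$ for $s\in\C$. Since $v(F_s)\geq1$, we have $c_o(F_s)\leq c$ by (V4). By semicontinuity, $c_o(F_s)=c$ for all but finitely many $s$.

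Complete $\ell_3,\ell_4$ to linear coordinates. Let $g$ have degree $e$ for positive integer weights $(a,b)$. For $\rho\neq0$, the function
$$f(\ell_1,\ell_2,\rho^a\ell_3,\rho^b\ell_4)+g(\ell_3,\ell_4)$$
is $F_{\rho^{-e}}$ in other linear coordinates. For $\rho=0$ it is $f|_V+g$. By Proposition \ref{p:known}(3) and (4), $\mu(F_s)\leq9\cdot45=405$ for all but finitely many $s$.

Let $d$ be the denominator of $c$. Proposition \ref{p:known}(5) gives $\varphi(d)\leq405$. But $d\geq1/\eta>1806$. If $d$ has at most four prime divisors, then
$$\varphi(d)\geq\tfrac12\cdot\tfrac23\cdot\tfrac45\cdot\tfrac67\,d>412 .$$
If it has at least five, then $\varphi(d)\geq1\cdot2\cdot4\cdot6\cdot10=480$. This is a contradiction.

\subsection{The slices in the case $x_1+2x_2>9/10$}

From now on we assume $x_1+2x_2>9/10$.

\begin{Proposition}\label{p:fibre}
There is $u=u_1-\gamma(u_2)$, with $\gamma\in L[u_2]$, such that $v$ is monomial in $(u,u_2)$ over $L$. Moreover, either all monomials $Y_1^iY_2^j$ of the reduction of $f$ satisfy $i+j\leq3$, or they all satisfy $2i+j\leq4$.
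\end{Proposition}

\begin{proof}
We first find $u$ with $v(u)=x_1$, and $D\geq0$, such that the monomials of the reduction of $f$ satisfy
\begin{equation}\label{e:degree}
i(x_1+D)+j(x_2-D/2)\leq1 .
\end{equation}

\emph{Step 1.} Among the elements of $u_1+L^\circ[u_2]$, choose $u_0$ with maximal value $b_1=v(u_0)$. Then $x_2\leq b_1\leq x_1$. Let $w$ be the monomial valuation attached to $u_0$. Since $f\in L^\circ[u_0,u_2]$, the polynomial $f_w$ has degree at most $w(f)$ for the weights $(b_1,x_2)$. If $b_1=x_1$, take $u=u_0$ and $D=0$.

Suppose $b_1<x_1$, and let $P$ be as in Lemma \ref{l:roots}. Write its weighted degree as $b_1+D$, so that $D\geq0$. Then $2(b_1+D)\leq w(f)\leq1-2(x_1-b_1)$. Hence
\begin{equation}\label{e:D}
x_1+D\leq\tfrac12,\qquad x_2-D/2>\tfrac15 ,
\end{equation}
where the second inequality follows from the first and from $x_1+2x_2>9/10$. As $b_1+D<1/2<3x_2$, the polynomial $P$ has ordinary degree at most $2$.

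If $Y_1Y_2$ or $Y_1^2$ occurred in $P$, we would have $D\geq x_2$. This would give $x_1+x_2\leq1/2$, and so $x_1+2x_2\leq3/4$. Thus we may write $P=Y_1-p(Y_2)$ with $\deg p\leq2$.

If $x_2\deg p\leq b_1$, then $p$ lifts to an element of $L^\circ[u_2]$ with the same initial form as $u_0$. This contradicts the maximality of $b_1$. Therefore $\deg p=2$ and $D=2x_2-b_1>0$.

\emph{Step 2.} Consider the elements
$$u=u_0-\gamma_2u_2^2-\gamma_1u_2-\gamma_0,\qquad \gamma_j\in L,\quad v(\gamma_j)\geq b_1-jx_2 .$$
Choose one with $v(u)$ maximal. Lifting $p$ shows that $v(u)>b_1$. So the subtracted polynomial has reduction $p$, and $v(\gamma_2)=-D$. Also $\gamma_0,\gamma_1\in L^\circ$. Consequently $Q=-u/\gamma_2$ lies in $L^\circ[u_0,u_2]$ and is monic of degree $2$ in $u_2$. The products
$$Q^iu_0^ku_2^l\qquad(i,k\geq0,\ l\in\{0,1\})$$
therefore form an $L^\circ$-basis of $L^\circ[u_1,u_2]$.

Now let $w$ be the monomial valuation attached to $u$. The basis element above has value $i(v(u)+D)+kb_1+lx_2$. Its reduction is a nonzero multiple of $Y_1^ip(Y_2)^kY_2^l$. These reductions are linearly independent. Hence $f_w$ is a combination of the reductions of basis elements of value at most $w(f)\leq1$. Since $b_1/2=x_2-D/2\leq x_2$, every monomial of $f_w$ satisfies
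$$i(v(u)+D)+j(x_2-D/2)\leq1 .$$
Here $v(u)+D>2x_2>2/5$ and $x_2-D/2>1/5$, by \eqref{e:D}.

Suppose $v(u)<x_1$. The square of the new relation in Lemma \ref{l:roots} divides $f_w$. So this relation has degree at most $1/2$ for these weights, and it involves only $Y_1,1,Y_2,Y_2^2$. Subtracting a lift of it as before increases $v(u)$, and preserves the conditions on the $\gamma_j$. This contradicts maximality. Hence $v(u)=x_1$, and \eqref{e:degree} holds.

\emph{Step 3.} Put $a=x_1+D$ and $b=x_2-D/2$. Then $a\geq b$ and $a+2b>9/10$. Also $a\leq1/2$, by \eqref{e:half} or \eqref{e:D}. So $b>1/5$.

If $i\geq1$ and $i+j\geq4$, then $ia+jb\geq a+3b>1$. Also $5b>1$. Thus $Y_2^4$ is the only monomial of degree greater than $3$ allowed by \eqref{e:degree}. If it occurs, then $b\leq1/4$ and $a>2/5$. Then $2a+b>1$, so $Y_1^2$ is the only allowed monomial with $i\geq2$. In this case all monomials satisfy $2i+j\leq4$.
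\end{proof}

\subsection{The genus one fibration}

Let $K'$ be the algebraic closure of $\C(\bar z_3,\bar z_4)$ in $K$, and let $\Bbbk$ be an algebraic closure of $K'$. Put $\omega'=d\bar z_3\wedge d\bar z_4$, $y_1=\bar u$ and $y_2=\bar u_2$.

The initial forms of elements of $L$ lie in $\Bbbk$. Since $v$ is monomial in $(u,u_2)$, we have $R\subset\Bbbk[y_1,y_2]$. Conversely $y_1,y_2\in K(\bar\pi)\subset K\Bbbk$. With Proposition \ref{p:cone}(3), this gives
$$K\Bbbk=\Bbbk(y_1,y_2),\qquad\omega=dy_1\wedge dy_2\wedge\omega' .$$

The polynomial $\bar f\in\Bbbk[y_1,y_2]$ has the monomials described in Proposition \ref{p:fibre}. In the cubic case, a linear change of determinant one over $\Bbbk$ removes the term $y_1^3$. So in both cases
$$\bar f=h_2y_1^2+h_1y_1+h_0,\qquad h_i\in\Bbbk[y_2],$$
where $\deg h_2\leq1$, and $q=h_1^2-4h_2h_0$ has degree at most $4$. Proposition \ref{p:cone}(2), applied to minus the degree in $y_1$, shows that $h_2\neq0$.

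Let $\lambda$ be a new variable. Put $Y=2h_2y_1+h_1$ and $q_\lambda=q+4\lambda h_2$. Then
\begin{equation}\label{e:square}
\bar f-\lambda=\frac{Y^2-q_\lambda}{4h_2},\qquad \omega=\frac{dY\wedge dy_2\wedge\omega'}{2h_2}.
\end{equation}

We claim that $\deg q\geq3$. Otherwise, let $\xi$ be minus the total degree in $(Y,y_2)$. Then $\xi(\omega)=\xi(\bar f)=\deg h_2-2<0$, which contradicts Proposition \ref{p:cone}(2).

It follows that $q_\lambda$ has no multiple root. Indeed, a multiple root in $\Bbbk$ would be a multiple root of $h_2$. A multiple root outside $\Bbbk$ would force $q/h_2$ to be constant.

So $K$ is the function field of a curve of genus one over $K'(\bar f)$. Over $\Bbbk(\lambda)$, with $\lambda=\bar f$, it is the curve $Y^2=q_\lambda(y_2)$. Its differential $dy_2/Y$ equals $\omega/(d\bar f\wedge\omega')$. This differential is defined over $K'(\bar f)$, and is homogeneous of degree $-(\eta+x_3+x_4)$.

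The invariants $G_k(q_\lambda)$ depend only on the curve and the differential. They are therefore fixed by $\operatorname{Gal}(\Bbbk/K')$. They are also homogeneous of degree $k(\eta+x_3+x_4)$, if $\lambda$ is given degree $1$. Write
$$G_k(q_\lambda)=\sum_jg_{k,j}\lambda^j,\qquad s_{k,j}=g_{k,j}\,(\omega')^{-k}\qquad(k=4,6).$$
Then $g_{k,j}\in K'$, and $s_{k,j}$ is a rational section of the $k$-th anticanonical bundle of $K'$. It is homogeneous of degree
\begin{equation}\label{e:degs}
\deg s_{k,j}=k\eta-j .
\end{equation}

For a divisorial valuation $w$ of $K'$ with value group $\Z$, let $\ord_w$ be the usual order of vanishing. Thus $\ord_ws_{k,j}=w(g_{k,j})-k(w(\omega')-1)$. For $\theta\in\Q$ put
$$\Psi_w(\theta)=\min_{k,j}\frac{\ord_ws_{k,j}+j\theta}{k}.$$

\begin{Lemma}\label{l:Psi}
We have
\begin{equation}\label{e:Psi}
1-\Psi_w(\theta)=\min_\xi\big(\xi(\omega)-\min\{\xi(\bar f),\theta\}\big),
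\end{equation}
where $\xi$ runs over the divisorial valuations of $K$ extending $w$. In particular,
\begin{equation}\label{e:upper}
\Psi_w(\theta)\leq1+\eta\theta .
\end{equation}
\end{Lemma}

\begin{proof}
Here $\lambda$ is an independent variable. Extend $w$ to $K'(\lambda)$ with centre $0$ and radius $\theta$. Apply Lemma \ref{l:quartic} to $F=K'(\lambda)$, $\Omega=\omega'\wedge d\lambda$ and $q_\lambda$. By \eqref{e:square}, it gives
$$\min_\zeta\big(\zeta(\omega\wedge d\lambda)-\zeta(\bar f-\lambda)\big)=\theta+1-\Psi_w(\theta),$$
where $\zeta$ runs over the divisorial extensions to $K(\lambda)$.

Let $\xi=\zeta|_K$, and let $\rho$ be the radius of $\lambda$ over $K$. Then $\zeta(\omega\wedge d\lambda)=\xi(\omega)+\rho$. Also $\rho\geq\zeta(\lambda)=\theta$ and $\rho\geq\zeta(\bar f-\lambda)$. Either $\zeta(\bar f-\lambda)=\min\{\xi(\bar f),\theta\}$, or $\xi(\bar f)=\theta$. In both cases
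$$\zeta(\omega\wedge d\lambda)-\zeta(\bar f-\lambda)\geq\xi(\omega)+\theta-\min\{\xi(\bar f),\theta\}.$$
For a given $\xi$, equality holds for its extension with centre $0$ and radius $\theta$. This proves \eqref{e:Psi}.

Put $m=\min\{\xi(\bar f),\theta\}$. By Proposition \ref{p:cone}(2), $\xi(\omega)-m\geq cm-m\geq-\eta\theta$. This proves \eqref{e:upper}.
\end{proof}

\subsection{End of the proof}

The integral closure of $\C[\bar z_3,\bar z_4]$ in $K$ is a graded subring of $R$, with fraction field $K'$. Hence $K'=\C(C)(T)$. Here $C$ is a smooth projective curve, $\C(C)$ is the field of elements of degree zero, and $T$ is homogeneous of positive degree.

For each $p\in C$, take a nonconstant function on $C$ whose only pole is $p$. It does not lie in $R$, since $R_0=\C$. As $R$ is normal, it has a pole along a prime divisor $Z_p\subset X$. This divisor is $\C^*$-invariant. Write
$$\ord_{Z_p}|_{K'}=e_pw_p,\qquad w_p|_{\C(C)}=r_p\ord_p,$$
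where $w_p$ has value group $\Z$, and $e_p,r_p$ are positive integers. By invariance, $w_p(\sum\phi_iT^i)=\min_iw_p(\phi_iT^i)$ for $\phi_i\in\C(C)$. The divisors $Z_p$ are distinct. So for almost all $p$ we have $w_p(T)=0$, and hence $r_p=1$. Define $\chi$ as in Lemma \ref{l:curve}.

\emph{A degree formula.} For a homogeneous element $h=\phi T^i$ of $K'$, we have $\sum_pw_p(h)/r_p=i\sum_pw_p(T)/r_p$. This is a fixed multiple of $\deg h$, and the multiple is positive. Indeed, all $w_p$ are nonnegative on $\bar z_3$ and $\bar z_4$. They cannot all vanish on both, because a quotient $\bar z_3^{\,a}/\bar z_4^{\,b}$ of degree zero is a nonconstant function on $C$. So
$$\sum_p\frac{w_p(h)}{r_p}=\frac{\deg h}{\nu}\qquad\text{for some }\nu>0 .$$

Let $\sigma$ be a nonzero rational $1$-form on $C$. By (V2), the form $\sigma\wedge dT/T$ has order $r_p(\ord_p\sigma+1)-1$ at $w_p$. These orders, divided by $r_p$, add up to $-\chi$. Every nonzero $s_{k,j}$ has the form $h\,(\sigma\wedge dT/T)^{-k}$, with $h$ homogeneous of the same degree. By \eqref{e:degs},
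\begin{equation}\label{e:sum}
\sum_p\frac{\ord_{w_p}s_{k,j}}{r_p}=k\delta-\frac j\nu,\qquad\text{where }\ \delta=\chi+\frac\eta\nu .
\end{equation}

\emph{Three consequences of Lemma \ref{l:Psi}.}

(a) All orders $\ord_{w_p}s_{k,j}$ are nonnegative. To see this, take $\theta=0$ and $\xi=\ord_{Z_p}/e_p$ in \eqref{e:Psi}. We have $\xi(\bar f)\geq0$, and $\xi(\omega)=1/e_p\leq1$ by Proposition \ref{p:cone}(1). So $\Psi_{w_p}(0)\geq0$.

(b) Some $s_{k,j}$ with $j\geq1$ is nonzero. Otherwise $\Psi_{w_p}$ would be constant, which contradicts \eqref{e:upper} as $\theta\to-\infty$. For this pair $(k,j)$, (a) and \eqref{e:sum} give $\nu\delta\geq j/k\geq1/6$.

(c) For every $p$ there is a $k\in\{4,6\}$ with $\ord_{w_p}s_{k,0}\leq k$. Indeed, \eqref{e:upper} gives $\Psi_{w_p}(7)\leq1+7\eta<7/6$. By (a), the terms with $j\geq1$ in the definition of $\Psi_{w_p}(7)$ are at least $7/6$. So $\ord_{w_p}s_{k,0}<7k/6$ for some $k$. As the order is an integer and $k\leq6$, it is at most $k$.

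By (b), we have $\delta>0$ and
$$0<1-\frac\chi\delta=\frac{\eta}{\nu\delta}\leq6\eta<\frac1{301}.$$
In particular $0<\chi<\delta$. By (a), (c) and \eqref{e:sum}, the orders $n_{k,p}=\ord_{w_p}s_{k,0}$ of the nonzero sections $s_{k,0}$ satisfy the hypotheses of Lemma \ref{l:curve}. That lemma gives $1-\chi/\delta\geq1/301$, a contradiction.

Both cases are impossible, and Theorem \ref{t:main} follows. \qed

\section{Proofs of the applications of Theorem \ref{t:main}}\label{s:appl}

\subsection{Proof of Corollary \ref{c:int}}

By resolution of singularities, $|f|^{-2t}$ is not integrable near $o$ for $t=c_o(f)$. So the hypothesis gives $c_o(f)>1805/1806$. Theorem \ref{t:main} then gives $c_o(f)\geq1$. \qed

\subsection{Proof of Corollary \ref{c:quot}}

By \cite{dFEM}, the log canonical threshold of an ideal on a variety with quotient singularities is also the threshold of an ideal on a smooth variety of the same dimension. Now apply Theorem \ref{t:main}. \qed

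\subsection{Proof of Corollary \ref{c:three}}

For (1), apply Theorem \ref{t:main} and Proposition \ref{p:known}(4) to $g+z_4^2$.

For (2), suppose that $\epsilon=1-c_o(g)$ lies in $(0,1/42)$. Put $b=\lfloor1/\epsilon\rfloor+1\geq43$. Then $1-c_o(g+z_4^b)=\epsilon-1/b>0$. If $b=43$, this number is less than $\frac1{42}-\frac1{43}=\frac1{1806}$. If $b>43$, it is at most $\frac1{b(b-1)}<\frac1{1806}$. Both contradict Theorem \ref{t:main}. \qed

\end{document}
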